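# Aging and equilibration in the random energy model under Metropolis and heat-bath dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how long Bouchaud's trap model describes the random energy model under Metropolis dynamics, heat-bath dynamics, and all dynamics in between. We prove that the arcsine law of aging holds almost surely on the exponential time-scales of the aging regime, up to an explicit time fixed by the site percolation threshold of the hypercube. Below the critical temperature this time is sharp. Beyond it the system is in equilibrium on a growing percolation cluster. We compute the resulting profile of convergence to the Gibbs measure and a second aging law, whose disorder average does not depend on the temperature.

A glassy system ages when the time it needs to forget its state grows with the time elapsed since its preparation. On time-scales that diverge with the volume, the usual explanation is Bouchaud's trap model [1,2]. The system rests in a deep valley, climbs to a threshold level common to all valleys, and falls into a new valley chosen at random. The random energy model (REM) [3] is the standard test of whether a microscopic dynamics behaves in this way.

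Ben Arous, Bovier and Gayrard [4,5] gave the first proof that it can. They treated the last time-scale before equilibrium and used random hopping dynamics, whose rates ignore the energy of the target state. That dynamics is now understood on shorter scales [6,7] and on the equilibrium scale itself [8].

Rates that depend on both energies are harder, because the trajectory then depends on the landscape. After work on a weakly asymmetric dynamics [9] and on a truncated REM [10], Černý and Wassmer [11] proved convergence of a clock process for Metropolis dynamics. Gayrard [12] then proved almost sure convergence of its correlation function to the trap model prediction. To our knowledge this is the strongest result available; see [13] for a recent account. It stops short of the random hopping equilibration time by a factor $\exp(c\sqrt{N\ln N})$, with an unspecified constant $c$. The question of [4], namely what happens just before equilibrium, has thus remained open for Metropolis dynamics.

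Here we answer it, for heat-bath dynamics as well. We extend the arcsine law up to a sharp threshold, and we identify the different law that holds from that threshold to equilibrium.

**The REM and its dynamics.** Let $E_x$, $x\in\{-1,1\}^N$, be independent standard Gaussian variables, with law $\mathbb P$. Put
$$\tau_x=e^{\beta\sqrt N E_x},\qquad Z_N=\sum_x\tau_x,\qquad \mu_N(x)=\tau_x/Z_N,\qquad \beta_c=\sqrt{2\ln2}.$$
The process $X_t$ jumps from $x$ to each neighbour $y\sim x$ at rate $c_{xy}/\tau_x$. Here $c_{xy}$ is a symmetric function of $(\tau_x,\tau_y)$ satisfying
$$\frac{\tau_x\tau_y}{\tau_x+\tau_y}\le c_{xy}\le\tau_x\wedge\tau_y. \tag{1}$$
The lower bound gives heat-bath dynamics and the upper bound gives Metropolis dynamics. The process is reversible for $\mu_N$. For fixed disorder, $P_t(x,y)$ is its transition kernel and $P$ is its law when started from the uniform distribution.

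**The trap model prediction.** Define the top at time $t$ by $T(t)=\{x:\tau_x>te^{-N^{3/4}}\}$. We study two correlation functions,
$$\Pi_N(t,s)=P\big(X\text{ visits at most one state of }T(t)\text{ during }[t,t+s]\big),$$
$$R_N(t,s)=P(X_t=X_{t+s}).$$
The first is the analogue of the one in [4], and the second is used in [12]. The trap model with exponent $\alpha\in(0,1)$ predicts the limit $H_\alpha(s/t)$ for both, where
$$H_\alpha(w)=\frac{\sin\pi\alpha}{\pi}\int_w^\infty\frac{dv}{(1+v)v^\alpha}.$$
Our $\alpha$ is the reciprocal of the $\alpha$ of [4].

Let $\Psi(v)=\mathbb P(\tau_x>v)$. For $\lambda>0$ define $g_N$, $r_N(\lambda)$ and $t^*_N(\lambda)$ by
$$\Psi(g_N)=2^{-N},\qquad \Psi(r_N(\lambda))=\lambda/N,\qquad t_N^*(\lambda)=g_N/r_N(\lambda).$$
The set $O_\lambda=\{x:\tau_x>r_N(\lambda)\}$ is site percolation on the cube, which is critical at $\lambda=1$ [14]. The time $t_N^*(\lambda)$ is the Arrhenius time for climbing from the deepest states to the energy level defining $O_\lambda$. With $\Delta_N=\beta\sqrt{N/(2\ln N)}$, Gaussian tail estimates give
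$$\ln g_N=\beta\beta_cN+O(\ln N),\quad \ln r_N(\lambda)\sim\beta\sqrt{2N\ln N},\quad \ln\frac{r_N(\lambda)}{r_N(\lambda')}=\Delta_N\Big(\ln\frac{\lambda'}{\lambda}+o(1)\Big). \tag{2}$$

Our first result says that the prediction holds until the percolation threshold is reached.

**Theorem 1.** *Let $\beta>0$. Suppose that $\ln t_N/(\beta^2N)\to\alpha\in(0,1)$, and that $t_N\le t^*_N(\lambda)$ for some $\lambda<1$ and all large $N$. Then, $\mathbb P$-almost surely, for all $w>0$,*
$$\lim_{N\to\infty}\Pi_N(t_N,wt_N)=\lim_{N\to\infty}R_N(t_N,wt_N)=H_\alpha(w).$$

**Remark:** This contains Theorem 1.1 of [12], in the same mode of convergence. It adds the times up to $t_N^*(\lambda)$, all the rates (1), and the function $\Pi_N$. Theorem 3 below shows that for $\beta>\beta_c$ the statement is false for every $\lambda>1$.

**The last time-scale.** Now let $\beta>\beta_c$ and $\alpha=\beta_c/\beta$. We say that a sequence $t_N$ is *at level* $\lambda$ if
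$$\ln t_N=\ln t^*_N(\lambda)+o(\Delta_N).$$
Multiplying a sequence by a constant does not change its level. Let $L=\lceil N^{2/3}\rceil$, and let $A_N(\lambda)$ be the union of the components of $O_\lambda$ with more than $L$ vertices. One should think of this set as the giant cluster.

Let $\theta(\lambda)$ be the largest root of $\theta=1-e^{-\lambda\theta}$. It is the survival probability of a Poisson($\lambda$) branching process. It is continuous, vanishes for $\lambda\le1$, and increases to $1$. Let $\gamma_1>\gamma_2>\dots$ be a Poisson process of intensity $\alpha y^{-\alpha-1}dy$, as in Ruelle's description of the Gibbs weights [15]. Attach independent marks $\xi_k$ with distribution function $\theta$, and put
$$Z(\lambda)=\sum_{k:\,\xi_k\le\lambda}\gamma_k .$$

**Theorem 2.** *Let $\beta>\beta_c$ and let $t_N$ be at level $\lambda$.*

*(i) If $\lambda>1$, then $\|P(X_{t_N}\in\cdot)-\mu_N(\,\cdot\,|A_N(\lambda))\|_{TV}\to0$ in $\mathbb P$-probability.*

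*(ii) For every $\lambda>0$, $\|P(X_{t_N}\in\cdot)-\mu_N\|_{TV}$ converges in law to $1-Z(\lambda)/Z(\infty)$. Its mean converges to $1-\theta(\lambda)$.*

**Remark:** Equilibrium is therefore reached at times $\exp\big(\beta\beta_cN-(\beta+o(1))\sqrt{2N\ln N}\big)$. There is no cutoff: the approach is spread over a window of width $\Delta_N$ in $\ln t$. Earlier bounds on this time for Metropolis dynamics are in [16,17].

**Theorem 3.** *Let $\beta>\beta_c$, let $t_N$ be at level $\lambda>1$, and let $s_N$ be at level $\lambda'>0$. Put $\ell=\lambda\wedge\lambda'$. Then, in law,*
$$\Pi_N(t_N,s_N)\to1-\frac{Z(\ell)}{Z(\lambda)},\qquad R_N(t_N,s_N)\to1-\frac{Z(\ell)}{Z(\lambda)}+\sum_{k:\,\xi_k\le\ell}\frac{\gamma_k^2}{Z(\lambda)Z(\lambda')},$$
*where an empty sum is zero. In particular,*
$$\mathbb E\,\Pi_N(t_N,s_N)\to1-\frac{\theta(\lambda\wedge\lambda')}{\theta(\lambda)}. \tag{3}$$

**Remark:** For $s_N=wt_N$, the limit of $\Pi_N$ is $0$, and the limit of $R_N$ is random and independent of $w$. So the last-scale result of [4] does not carry over to the rates (1). The system still ages, but it does so in $\ln t$, according to (3).

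The reason is that the deepest valleys have no common threshold. The $k$-th deepest state must climb to its own level $r_N(\xi_k)$, at which it joins a large cluster. The energy $-\sqrt{2N\ln N}$ and the spacing $\sqrt{N/\ln N}$ appear in the numerical and heuristic study [18]. Percolation of level sets is used in [12] to define valleys.

**Remark:** We do not determine the correlation functions when $t_N$ is exactly at level $1$. The crossover between Theorems 1 and 3 takes place there.

We outline the proofs before giving them. No clock process is used. We regard (1) as an electrical network, in which a deep state $x$ is tied to the bulk by an effective conductance $C_x$. Below level $1$, many traps compete and no single one matters. A variational argument then identifies the resolvent with that of a trap model with holding times $\tau_x/C_x$. This step is in the spirit of homogenization in perforated domains [19]. Above level $1$, finitely many states carry nearly all the mass, and each is either frozen or in equilibrium with the bulk.

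**Preliminary estimates.** We drop the index $N$ from $g$, $r$ and $\Delta$, and always take $N$ large.

The local exponent $a(v)=-v\Psi'(v)/\Psi(v)$ equals the Gaussian hazard rate at $\ln v/(\beta\sqrt N)$, divided by $\beta\sqrt N$. Hence $a$ is increasing, and $a(v_N)\to\alpha_0$ whenever $\ln v_N/(\beta^2N)\to\alpha_0>0$. If $a(v)\le\alpha'<1$, then $u\Psi(u)$ increases on $(0,v]$, and
$$\Psi(u)\le(v/u)^{\alpha'}\Psi(v)\quad(u\le v),\qquad \mathbb E[\tau_x;\tau_x\le v]\le\frac{v\Psi(v)}{1-\alpha'}. \tag{4}$$

Let $\mathcal E(f)=\sum c_{xy}(f(x)-f(y))^2$, summed over edges. Put $m_x=1\wedge\tau_x$ and $\bar f=\sum m_xf(x)/\sum m_x$. Apart from textbook facts we use one result, Proposition 3.1 of [11]. It states that, almost surely for large $N$, the chain with rates $(\tau_x\wedge\tau_y)/m_x$ has spectral gap at least an inverse power of $N$. Neither its statement nor its proof restricts $\beta>0$. By (1), there is thus a constant $K$ such that, almost surely for large $N$,
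$$\sum_xm_x(f(x)-\bar f)^2\le N^K\mathcal E(f)\quad\text{for all }f. \tag{5}$$
Set $\kappa=N^{-K-1}$.

Let $\nu$ be the uniform distribution on $\{x:\tau_x\ge e^{-N^{3/4}}\}$. The expected fraction of excluded states is at most $e^{-\sqrt N/(2\beta^2)}$, so this fraction tends to zero almost surely. We may therefore start the process from $\nu$, and we do so from now on. We have $\nu_x\le\delta_Nm_x$ with $\delta_N=2^{1-N}e^{N^{3/4}}$. Cauchy–Schwarz and (5) give
$$(\nu(f)-\bar f)^2\le\delta_NN^K\mathcal E(f). \tag{6}$$

Let $\mathcal K_\lambda(x)$ consist of $x$ and the vertices reached from $x$ by paths whose other vertices lie in $O_\lambda$. Call $x$ *$\lambda$-confined* if $|\mathcal K_\lambda(x)|\le L$. Call it *$\lambda$-free* if such paths of length at most $L$ reach at least $\exp(N^{3/5})$ vertices. These two events are disjoint. They depend only on the $\tau_y$ with $y\neq x$ within distance $L$ of $x$.

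**Lemma 1.** *(i) $\mathbb P(x\text{ is }\lambda\text{-free})\to\theta(\lambda)$ and $\mathbb P(x\text{ is }\lambda\text{-confined})\to1-\theta(\lambda)$.*

*(ii) If $\lambda<1$, then almost surely $\max_x|\mathcal K_\lambda(x)|\le N^2$ for large $N$.*

*(iii) If $x\in O_\lambda$ is $\lambda$-free, then for all $f$,*
$$f(x)^2\le\frac N{r(\lambda)}\Big(\mathcal E(f)+\kappa\sum_ym_yf(y)^2\Big).$$

*Proof.* The size of $\mathcal K_\lambda(x)$ is dominated by the total progeny of a branching process with offspring law $\mathrm{Bin}(N,\lambda/N)$. This gives $\liminf\mathbb P(\text{confined})\ge1-\theta(\lambda)$. It also gives
$$\mathbb P(|\mathcal K_\lambda(x)|>N^2)\le\mathbb P\big(\mathrm{Bin}(N^3,\lambda/N)\ge N^2\big).$$
For $\lambda<1$ this is exponentially small in $N^2$, and (ii) follows by a union bound.

For (i) it remains to show that $\liminf\mathbb P(\text{free})\ge\theta(\lambda)$ when $\lambda>1$. We grow a tree in disjoint subcubes, a standard device for percolation on the cube (see [20]). Fix an integer $k$. Each tree vertex $v$ owns a subcube in which no vertex other than $v$ has been examined, and the root $x$ owns the whole cube. Examine $N-kL$ neighbours of $v$ in its subcube. Keep as children those lying in $O_\lambda$, up to a maximum of $k$. Give each child the subcube through it obtained by freezing, in addition, all coordinates that lead from $v$ to its children. These subcubes are disjoint, and each contains no examined vertex except its owner.

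For $L$ generations this is a branching process with offspring law $k\wedge\mathrm{Bin}(N-kL,\lambda/N)$. For $1<\lambda'<\lambda$ and large $N$, this law dominates $k\wedge\mathrm{Poisson}(\lambda')$. The survival probability of the latter process approaches $\theta(\lambda)$ as $k\to\infty$ and $\lambda'\uparrow\lambda$. On survival it grows exponentially, by the Kesten–Stigum theorem. Since $L\gg N^{3/5}$, (i) follows.

For (iii), choose among the reached vertices a $y$ minimizing $f(y)^2$. Since $m=1$ on $O_\lambda$, we have $f(y)^2\le e^{-N^{3/5}}\sum m f^2$. The edges of the path from $x$ to $y$ have conductance at least $r(\lambda)/2$, so $(f(x)-f(y))^2\le2L\,\mathcal E(f)/r(\lambda)$. Now use $f(x)^2\le2f(y)^2+2(f(x)-f(y))^2$ and $\ln r(\lambda)=o(N^{3/5})$. ∎

**Proof of Theorem 1.** Write
$$t=t_N,\quad T=T(t),\quad b=te^{-N^{3/4}},\quad n=2^N\Psi(b)=\mathbb E|T|,\quad \alpha'=(1+\alpha)/2.$$

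*Step 1: a network independent of the depths.* Put $h=\exp(N^{19/20})$ and
$$I=\{x:\tau_x>Nh,\ \tau_y\le h\text{ for all }y\sim x\},\qquad D=T\cap I.$$
No two points of $I$ are adjacent. Let $\mathcal F$ be generated by $I$ and $(\tau_y)_{y\notin I}$. Given $\mathcal F$, the $\tau_x$ with $x\in I$ are independent and are conditioned only to exceed $Nh$. Each $x\in I$ then belongs to $D$ with probability $p=\Psi(b)/\Psi(Nh)$, which is exponentially small in $N$. The idea of conditioning on everything except the depths of the traps is taken from [11].

Let $\tilde c_{xy}=\tau_y$ on edges with $x\in I$, and let $\tilde c=c$ on edges that do not meet $I$. Then $\tilde c$ is $\mathcal F$-measurable, and $c\le\tilde c\le(1+1/N)c$ by (1). Define the $\mathcal F$-measurable form
$$B(f)=\sum\tilde c_{xy}(f(x)-f(y))^2+\kappa\sum_xm_xf(x)^2.$$
By (5),
$$\mathcal E(f)\le B(f),\qquad B(f-\bar f)\le(1+2/N)\,\mathcal E(f). \tag{7}$$
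Let $G$ be the inverse of the matrix of $B$. It is the Green function of a killed chain, so it is symmetric and nonnegative, and $\kappa\sum_yG(x,y)m_y=1$. For $x\in I$ put
$$C_x=\frac1{G(x,x)}=\min\{B(f):f(x)=1\},\qquad z_x=\frac{\tau_x}{tC_x}.$$
Finally set
$$\Lambda=\sum_{x\in I}C_x\frac{\Psi(tC_x)}{\Psi(Nh)},\qquad W=\sum_{x\in D}\ \sum_{y\in T\setminus\{x\}}G(x,y),\qquad \langle\varphi\rangle=\int_0^\infty\varphi(z)\,\alpha z^{-\alpha-1}dz.$$

**Lemma 2.** *There are $\lambda_1<1$ and $c_0>0$ such that, with $C_*=2N^3r(\lambda_1)$, almost surely for large $N$:*

*(a) $\kappa\le C_x\le C_*$ for all $x\in I$;*

*(b) $e^{c_0\Delta}C_*\le\Lambda\le2^Ne^{-c_0N}$;*

*(c) $t^{-1}\sum_{x\notin T}\tau_x+C_*|T\setminus I|+NC_*^2W=o(\Lambda)$.*

*Moreover, for each continuous $\varphi$ with $|\varphi(z)|\le\mathrm{const}\cdot(1\wedge z)$, almost surely*
$$\Lambda^{-1}\sum_{x\in D}C_x\varphi(z_x)\to\langle\varphi\rangle. \tag{8}$$

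*Proof.* Since $\lambda<1$, we can choose $\lambda_1<1<\lambda_2$ so close to $1$ that
$$\frac{\beta_c}{\beta}\ln\frac{\lambda_2}{\lambda}>\ln\frac{\lambda_2}{\lambda_1}. \tag{9}$$
This is the only use of the hypothesis $\lambda<1$.

(a) The lower bound holds because $m_x=1$. For the upper bound, test $B$ on the indicator of $\mathcal K_{\lambda_1}(x)$. By Lemma 1(ii), this set has at most $N^2$ vertices and at most $N^3$ boundary edges. Each boundary edge has conductance at most $r(\lambda_1)$.

(b) The upper bound follows from (a), since $\Psi(t\kappa)$ is exponentially small and $C_*/\Psi(Nh)=e^{o(N)}$.

For the lower bound, count the $\lambda_2$-free points of $I$. Their number has mean $(\theta(\lambda_2)+o(1))2^N\Psi(Nh)=2^{N-o(N)}$. Points at distance more than $2L$ contribute independently, so the variance is at most $e^{o(N)}$ times the mean. Almost surely, the number therefore eventually exceeds half its mean. Each such point has $C_x\ge C_-:=r(\lambda_2)/N$ by Lemma 1(iii). Since $u\Psi(u)$ increases up to $tC_*$,
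$$\Lambda\ge\tfrac14\theta(\lambda_2)\,2^NC_-\Psi(tC_-). \tag{10}$$
By hypothesis $tC_-\le g\,r(\lambda_2)/r(\lambda)$. The local exponent near $g$ tends to $\beta_c/\beta$, so (2) gives
$$\ln\frac\Lambda{C_*}\ge\Delta\Big(\frac{\beta_c}\beta\ln\frac{\lambda_2}\lambda-\ln\frac{\lambda_2}{\lambda_1}+o(1)\Big).$$
Together with (9), this proves (b).

(c) By (4) and (10), $\Lambda\ge\mathrm{const}\cdot ne^{-\alpha'N^{3/4}}$. On the other hand,
$$\mathbb E\sum_{x\notin T}\frac{\tau_x}t\le\frac{ne^{-N^{3/4}}}{1-\alpha'},\qquad \mathbb E|T\setminus I|\le nN\Psi(h)\le ne^{-N^{4/5}}.$$
Since $\sum_{x\in I}G(x,y)\le1/\kappa$ for every $y$, we also have
$$\mathbb E[W|\mathcal F]\le\frac p\kappa\big(p|I|+|T\setminus I|\big),\qquad\text{so}\qquad \mathbb EW\le \frac{pn}\kappa.$$
Almost surely, each of these three variables is eventually at most $N^2$ times its mean. Since $\ln C_*=o(N^{3/4})$, (c) follows.

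To prove (8), work on the $\mathcal F$-measurable event where (a) and (b) hold. For $x\in I$,
$$\frac{\Psi(Nh)}{\Psi(tC_x)}\,\mathbb E[\varphi(z_x)1_{x\in T}|\mathcal F]=\int_{b/(tC_x)}^\infty\varphi(z)\,a(tC_xz)\,\frac{\Psi(tC_xz)}{\Psi(tC_x)}\,\frac{dz}z .$$
Uniformly in $x$, the lower limit tends to $0$, and the density multiplying $\varphi$ converges locally uniformly to $\alpha z^{-\alpha-1}$. For $z\le1$ the integrand is $O(z^{-\alpha'})$ by (4). The range $z>J$ contributes at most a constant times $\Psi(tC_xJ)/\Psi(tC_x)$, and this ratio tends to $J^{-\alpha}$. So the integral tends to $\langle\varphi\rangle$ uniformly in $x$.

The sum in (8) therefore has conditional mean $(\langle\varphi\rangle+o(1))\Lambda$. The same computation for $\varphi^2$ bounds its conditional variance by $O(C_*\Lambda)$. Since $C_*/\Lambda\le e^{-c_0\Delta}$ is summable in $N$, Chebyshev's inequality and Borel–Cantelli give (8). ∎

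Let $\varphi_q(z)=qz/(1+qz)$. Fix a realization for which the preceding almost sure statements hold, including (8) for all $\varphi_q$ and $\varphi_q\varphi_{q'}$ with rational $q,q'>0$. The rest of the proof is deterministic.

*Step 2: a lower bound on the energy.* Fix a rational $q>0$ and put $v_x=q\tau_x/t$. For $x\in D$ let
$$V_x=\frac{C_xv_x}{C_x+v_x}=C_x\varphi_q(z_x),$$
and let $V_x=0$ otherwise. By (8), $U:=\sum_xV_x\sim\langle\varphi_q\rangle\Lambda$. We claim that for every $D'\subset D$ and every $f$,
$$\Big(1+\frac2N\Big)\mathcal E(f)+\sum_{D'}v_xf(x)^2\ \ge\ \Big(\sum_{D'}V_x-C_*^2W\Big)\bar f^{\,2}+\sum_{D'}\frac{(v_xf(x)-V_x\bar f)^2}{v_x}. \tag{11}$$
Indeed, $B(\psi)\ge2\,j\cdot\psi-j\cdot Gj$ for all vectors $\psi$ and $j$. Take $\psi=\bar f-f$ and $j=\bar f\,V1_{D'}$. By (7),
$$\Big(1+\frac2N\Big)\mathcal E(f)\ge2\bar f\sum_{D'}V_x(\bar f-f(x))-\bar f^{\,2}\Big(\sum_{D'}\frac{V_x^2}{C_x}+C_*^2W\Big).$$
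Add $\sum_{D'}v_xf(x)^2$ and complete the square, using $1/C_x+1/v_x=1/V_x$. This gives (11).

*Step 3: the position at an exponential time.* Let $Q(f)=\mathcal E(f)+\sum_xv_xf(x)^2$, and let $u$ solve $Q(u,f)=\nu(f)$ for all $f$. By reversibility, $\rho(x)=v_xu(x)$ is the law of $X$ at an independent exponential time of mean $t/q$. We show that
$$\sum_x|\rho(x)-V_x/U|\to0. \tag{12}$$

Let $S$ be the union of the clusters $\mathcal K_{\lambda_1}(x)$ over $x\in T\setminus I$. Both $|S|$ and the total conductance of its boundary are at most $C_*|T\setminus I|$. Consider the test function
$$f_0=(1-GV)_+1_{S^c}.$$
It takes values in $[0,1]$ and vanishes on $T\setminus I$. On $D$ it satisfies $f_0(x)\le1-V_x/C_x=V_x/v_x$. Since $\mathcal E(GV)\le B(GV)=V\cdot GV$, Lemma 2(c) yields
$$Q(f_0)\le\sum_D\Big(\frac{V_x^2}{C_x}+\frac{V_x^2}{v_x}\Big)+C_*^2W+C_*|T\setminus I|+\sum_{x\notin T}v_x=(1+o(1))U.$$
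By Lemma 2(b),
$$\nu(f_0)\ge1-\nu(GV)-\nu(S)\ge1-\delta_N(U/\kappa+|S|)=1-o(1).$$
From $\nu(f_0)^2=Q(u,f_0)^2\le Q(u)Q(f_0)$ we get $Q(u)\ge(1-o(1))/U$. Also $Q(u)=\nu(u)$ and $\delta_NN^KU\to0$, so (6) gives $\bar u\sim Q(u)$.

Now apply (11) with $f=u$ and $D'=D$:
$$(1+o(1))\,\bar u\ \ge\ (1-o(1))\,U\bar u^2+\sum_D\frac{(\rho(x)-V_x\bar u)^2}{v_x}.$$
Since $U\bar u\ge1-o(1)$, it follows that $U\bar u\to1$ and that the last sum is $o(1/U)$.

For an integer $J$, the points with $z_x\le J$ have $v_x\le(1+qJ)V_x$. By Cauchy–Schwarz,
$$\sum_{x\in D,\ z_x\le J}|\rho(x)-V_x/U|\to0.$$
The points with $z_x>J$ have $V_x\le2C_x\varphi_{1/J}(z_x)$. By (8), their mass under $V/U$ is asymptotically $O(J^{-\alpha})$. As $\rho$ and $V/U$ are both probability measures, (12) follows on letting $J\to\infty$.

*Step 4: return probabilities.* Fix a second rational $q'>0$ and put $v'_y=q'\tau_y/t$. For $x\in T$, let $P^\circ_s(x,x)$ be the probability, starting from $x$, of being at $x$ at time $s$ without having visited $T\setminus\{x\}$. Define
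$$\Gamma_x=\min\Big\{\mathcal E(f)+\sum_{y\ne x}v'_yf(y)^2:\ f(x)=1\Big\}.$$
Define $\Gamma_x^\circ$ in the same way, with the additional constraint $f=0$ on $T\setminus\{x\}$. The variational formula for the diagonal of the resolvent reads
$$\int_0^\infty q'e^{-q'w}P_{wt}(x,x)\,dw=\frac{v'_x}{v'_x+\Gamma_x}, \tag{13}$$
and the same identity holds with $P^\circ$ and $\Gamma^\circ$.

Call $x\in D$ *regular* if $C_xG(x,y)\le1/N$ for all $y\in T\setminus\{x\}$. At most $NC_*W$ points of $D$ are not regular. By Lemma 2(c), their mass under $V/U$ tends to zero.

For regular $x$, the function $(C_xG(x,\cdot)-1/N)_+/(1-1/N)$ is admissible for $\Gamma_x^\circ$. For $y\notin T$ we have $v'_y\le q'e^{-N^{3/4}}m_y\le\kappa m_y$. Hence
$$\Gamma_x\le\Gamma_x^\circ\le(1-1/N)^{-2}B(C_xG(x,\cdot))=(1-1/N)^{-2}C_x.$$
Conversely, let $f$ be the minimizer for $\Gamma_x$. Inequality (11), with $q'$ in place of $q$ and $D'=D\setminus\{x\}$, gives $\bar f^{\,2}=O(C_*/\Lambda)=o(1)$. Then (7) gives
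$$(1+2/N)\Gamma_x\ge B(f-\bar f)\ge C_x(1-\bar f)^2.$$
So $\Gamma_x/C_x$ and $\Gamma^\circ_x/C_x$ tend to $1$ uniformly over regular $x$. For these $x$, both versions of (13) equal $\varphi_{q'}(z_x)+o(1)$.

*Step 5: inversion.* Put
$$F_N(s,w)=\sum_xP(X_{st}=x)P_{wt}(x,x),\qquad F^\circ_N(s,w)=\sum_{x\in T}P(X_{st}=x)P^\circ_{wt}(x,x).$$
Let $F$ denote either function. By (8), (12) and Step 4,
$$\iint qq'e^{-qs-q'w}F(s,w)\,ds\,dw\ \to\ \frac{\langle\varphi_q\varphi_{q'}\rangle}{\langle\varphi_q\rangle}=\frac{\sin\pi\alpha}\pi\int_0^\infty\frac{q'v}{q+q'v}\,\frac{dv}{(1+v)v^\alpha}.$$
The equality uses $\langle\varphi_q\rangle=\pi\alpha q^\alpha/\sin\pi\alpha$ and the substitution $v=qz$. Under the density $qq'e^{-qs-q'w}$, the event $w/s<v$ has probability $q'v/(q+q'v)$. The right side is thus the same transform of $H_\alpha(w/s)$. These exponentials span a dense subspace of $L^1((0,\infty)^2)$, and $0\le F\le1$. Hence the averages of $F$ over rectangles converge to those of $H_\alpha(w/s)$.

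By the spectral theorem, $F$ is nonincreasing in $w$. Fix $s,w>0$ and a small $\delta>0$. For $s'\in[s-\delta,s]$ and $w'\in[\delta,2\delta]$, the laws of $X_{s't}$ and $X_{st}$ differ in total variation by at most
$$P(X_{s't}\ne X_{st})=1-F_N(s',s-s')\le1-F_N(s',w').$$
This bounds $|F(s,w'')-F(s',w'')|$ for every $w''$. Average over $s'$ and $w'$, and over $w''$ in $[w-\delta,w]$ or in $[w,w+\delta]$. Let $N\to\infty$ and then $\delta\to0$. Since $H_\alpha$ is continuous and $H_\alpha(0)=1$, monotonicity in $w$ gives $F(s,w)\to H_\alpha(w/s)$.

Taking $F=F_N$ and $s=1$ proves the claim for $R_N$. Next, $P(X_{st}\in T)\ge F^\circ_N(s,w)$ for arbitrarily small $w$, so $P(X_{st}\in T)\to1$ for every $s>0$. The claim for $\Pi_N$ now follows from
$$F_N^\circ(1,w)\le\Pi_N(t,wt)\le F_N(1,w)+P(X_t\notin T)+P(X_{(1+w)t}\notin T).\qquad∎$$

**Proofs of Theorems 2 and 3.** List the states as $x_1,x_2,\dots$ in decreasing order of $\tau$.

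*Step 1: the deepest states and their surroundings.* We have $2^N\Psi(gy)\to y^{-\alpha}$ for all $y>0$. By extreme value theory, $(\tau_{x_k}/g)_k$ converges in law to $(\gamma_k)_k$. The second bound in (4), applied with $v$ a small multiple of $g$, shows that the convergence holds in $\ell^1$. In particular $Z_N/g$ is tight.

Fix $M$. The positions $x_1,\dots,x_M$ are uniform, so with probability tending to one their mutual distances exceed $2L$. Given these positions and their weights, the other weights are independent and conditioned to be smaller than $\tau_{x_M}$. The $M$ balls of radius $L$ contain $e^{o(N)}$ sites, while $2^N\Psi(\tau_{x_M})$ is tight. The conditioning therefore changes the law of the weights in the punctured balls by $o(1)$ in total variation.

This has two consequences. First, with probability tending to one, all weights in the punctured balls are below $\sqrt g$. Second, by Lemma 1(i) and the monotonicity of $A_N(\lambda)$ in $\lambda$, jointly for finitely many $\lambda$,
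$$\big(\tau_{x_k}/g,\ 1_{x_k\in A_N(\lambda)}\big)_{k\le M}\to\big(\gamma_k,\ 1_{\xi_k\le\lambda}\big)_{k\le M}\quad\text{in law}. \tag{14}$$

Let $t$ be at level $\lambda>0$, and fix a small $\eta>0$. For $k\le M$, call $x_k$ *mobile* if it is $(\lambda-\eta)$-free and *frozen* if it is $(\lambda+\eta)$-confined. Mobile states belong to $A_N(\lambda)$ and frozen states do not. The probability that some $x_k$ is neither is at most
$$M\big(\theta(\lambda+\eta)-\theta(\lambda-\eta)\big)+o(1).$$
We take the limits $N\to\infty$, $\eta\to0$, $M\to\infty$ in this order, so this event can be discarded. Below, $o(\cdot)$ refers to convergence in $\mathbb P$-probability as $N\to\infty$.

*Step 2: frozen states.* Let $x$ be frozen and put $\mathcal K=\mathcal K_{\lambda+\eta}(x)$. For the stationary process, the expected number of jumps out of $\mathcal K$ during $[0,t]$ is at most $tLNr(\lambda+\eta)/Z_N$. By (2),
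$$P_x(X\text{ leaves }\mathcal K\text{ before }t)\le\frac{tLNr(\lambda+\eta)}{\tau_x}=o(1). \tag{15}$$
By reversibility, $P_t(x,y)\le\tau_y/\tau_x\le\sqrt g/\tau_x$ for $y\in\mathcal K\setminus\{x\}$. Hence
$$P_t(x,x)=1-o(1). \tag{16}$$

*Step 3: mobile states.* Let $x$ be mobile, and let $f=P_t\phi$ with $0\le\phi\le1$. The spectral theorem gives $\mathcal E(f)\le Z_N/t$, a bound used for a similar purpose in [17]. Apply Lemma 1(iii) to $f-\bar f$, and use (2), (5) and (6):
$$(f(x)-\bar f)^2\le\frac{2NZ_N}{t\,r(\lambda-\eta)}=o(1),\qquad(\nu(f)-\bar f)^2\le\frac{\delta_NN^KZ_N}t=o(1).$$
These bounds are uniform in $\phi$. Writing $\varpi=\nu P_t$, we obtain
$$\|P_t(x,\cdot)-\varpi\|_{TV}=o(1). \tag{17}$$

*Step 4: the law at time $t$.* Let $\lambda>1$, so that $\theta(\lambda)>0$. In our order of limits, a mobile state exists with probability tending to one. Let $x_*$ be the deepest mobile state. Then $g/\tau_{x_*}$ is tight, and
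$$\varepsilon_M=\sum_{k>M}\tau_{x_k}/\tau_{x_*}$$
tends to zero in probability. We combine (16) and (17) with the identity $\tau_{x_*}P_t(x_*,y)=\tau_yP_t(y,x_*)$. This gives:

- $\varpi(y)=\tau_y\,\varpi(x_*)/\tau_{x_*}+o(1)$ for mobile $y$;
- $\varpi(y)=o(1)$ for frozen $y$;
- $\varpi(\{x_k:k>M\})\le\varepsilon_M+o(1)$.

Thus $\varpi$ is within $\varepsilon_M+o(1)$ of $\mu_N$ conditioned on the mobile states. That measure is within $\varepsilon_M$ of $\mu_N(\cdot|A_N(\lambda))$. This proves Theorem 2(i).

The distance between $\mu_N(\cdot|A_N(\lambda))$ and $\mu_N$ is $1-\mu_N(A_N(\lambda))$. So (14) and the $\ell^1$ convergence of the weights give the limit in Theorem 2(ii) for $\lambda>1$. The case $\lambda\le1$ follows because the distance to $\mu_N$ is nonincreasing in time and $Z(\lambda)\downarrow0$ as $\lambda\downarrow1$.

The marks are independent of the weights. Conditioning on the weights and on the set $\{k:\xi_k\le\lambda\}$ therefore gives
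$$\mathbb E\,\frac{Z(\ell)}{Z(\lambda)}=\frac{\theta(\ell)}{\theta(\lambda)}\qquad(\ell\le\lambda,\ 1<\lambda\le\infty). \tag{18}$$
The case $\lambda=\infty$ yields the limit of the mean and completes the proof of Theorem 2.

*Step 5: correlations.* By Theorem 2(i) and the Markov property, it suffices to start at a state $x=x_k\in A_N(\lambda)$ with $k\le M$, run the process for time $s=s_N$, and average with the weights $\mu_N(x_k|A_N(\lambda))$. We now classify $x$ as mobile or frozen at level $\lambda'$. With probability tending to one, $T(t_N)$ contains $x$ and no other state within distance $L$ of $x$.

If $x$ is frozen, (15) and (16) show that it contributes $1-o(1)$ to both correlation functions.

If $x$ is mobile, we may assume $\lambda'>1$. Fix an integer $J$. The times $js/J$, $1\le j\le J$, are all at level $\lambda'$. By (17) and Theorem 2(i),
$$\|P_{js/J}(x,\cdot)-\mu_N(\cdot|A_N(\lambda'))\|_{TV}=o(1).$$
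The contribution of $x$ to $R_N$ is therefore $\mu_N(x|A_N(\lambda'))+o(1)$.

For $\Pi_N$, note that $\mu_N(T(t_N)|A_N(\lambda'))=1-o(1)$. Up to an event of probability $o(1)$, a path from $x$ that visits no other top state must thus be at $x$ at all $J$ times. This has probability
$$P_{s/J}(x,x)^J=\mu_N(x|A_N(\lambda'))^J+o(1).$$
Its limit $(\gamma_k/Z(\lambda'))^J$ tends to zero almost surely as $J\to\infty$. So mobile states contribute nothing to $\Pi_N$.

Summing these contributions and using (14) gives the two limits in Theorem 3. Formula (3) follows from (18) and bounded convergence. ∎
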